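\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Mov}{\mathrm{Mov}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Lt}{\otimes^{\mathbf{L}}_\Lambda}

\title[Action--angle coordinates for stability conditions]{Action--angle coordinates for the stability conditions of threefold quotient singularities}
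\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any finite subgroup of $SL(3,\C)$. The McKay quiver defines a constant Poisson bracket on the space $\Theta$ of stability conditions for $G$-constellations. We prove that the volumes of the $g$ compact exceptional divisors in the moduli space, regarded as functions on $\Theta$, generate commuting flows of period one. Away from the divisorial walls this identifies $\Theta$ with $(\C^*)^g\times\h_{\rm reg}$, where $\h_{\rm reg}$ is the complement of a Weyl arrangement. As consequences, we count the integral stability conditions which induce a given polarisation, and we show that no wall contracts a divisor to a point. The coordinates exist for every graded non-commutative crepant resolution with a free summand, and mutation preserves them.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
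\tableofcontents

\section{Introduction}

The subject of this paper is the global structure of the space $\Theta$ of real stability conditions for the McKay quiver of a finite subgroup $G\subset SL(3,\C)$. In dimension two Kronheimer \cite{Kr} gave a complete answer: $\Theta$ is a Cartan subalgebra of type ADE, and each Weyl chamber is a copy of the ample cone of the minimal resolution. We look for the statement which takes its place in dimension three.

For each chamber $C\subset\Theta$, the moduli space $\M_C$ of stable $G$-constellations is a projective crepant resolution of $\C^3/G$ \cite{BKR,CI}, and each $\theta\in\overline C$ determines a nef class $L(\theta)$ on it. Nolla de Celis and Sekiya \cite{NS} treated the cyclic, dihedral and tetrahedral subgroups of $SO(3)$. They matched flops with mutations of the McKay quiver with potential, and found a region of $\Theta$ with one chamber for each resolution. Wemyss \cite{We} extended this to resolutions with fibres of dimension at most one; see also \cite{BCS}.

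For most groups, however, there are compact exceptional divisors $E_1,\dots,E_g$, as many as there are conjugacy classes of age two \cite{IR}. The dimension of $\Theta$ then exceeds the Picard number by $g$, and there are walls of Type~$0$, across which the resolution does not change. Every projective crepant resolution still occurs as some $\M_C$. This was proved by Craw and Ishii \cite{CI} for abelian groups and by Yamagishi \cite{Ya} in general; Ishii and Ueda \cite{IU} treated dimer models. These proofs send each chamber to a cone in the Grothendieck group, translate the cones by the line bundles $\OO(E_j)$, and cross one wall at a time. They show that the cones cover the preimage of the ample cone (see \cite[Lemma 3.2]{Ni}).

We show that these cones form a tiling, and we use it to determine $\Theta$ away from the divisorial walls. The $g$ extra dimensions turn out to be angles, canonically conjugate to the volumes of the $E_j$. Toric geometry suggests this answer. Dimer models define integrable systems \cite{GK}, their stability conditions define tropical curves \cite{Boc}, and tropical Jacobians appear as level sets in related systems \cite{IT}. For a non-abelian group we have no spectral curve to work with, and we argue with sheaves on the resolution instead.

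\subsection{Main theorem and consequences}

Let $S_i$ be the simple module at the vertex $i$ of the McKay quiver. The antisymmetrised adjacency matrix defines a Poisson bracket on $\Theta$:
\begin{equation}\label{bracket}
\{\theta_i,\theta_j\}:=\dim\Ext^1(S_j,S_i)-\dim\Ext^1(S_i,S_j).
\end{equation}
Let $\Theta^\circ\subset\Theta$ be the dense open cone on which $L(\theta)$ contracts no divisor. It contains all the chambers, as well as the interiors of the flopping walls and of the walls of Type~$0$.

Choose one line $\C x$ in each $G$-orbit of lines in $\C^3$ with non-trivial pointwise stabiliser $G_x\subset SL(2,\C)$. For each of them, $\theta\circ\Ind_{G_x}^G$ lies in the real Cartan subalgebra associated with $G_x$. Let $p(\theta)$ be the collection of these elements, $\h$ the image of $p$, and $\h_{\rm reg}\subset\h$ the complement of the root hyperplanes. A product $W$ of possibly folded Weyl groups permutes the components of $\h_{\rm reg}$ simply transitively (see Section \ref{sec:proof}).

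\begin{thm}\label{main}
For every finite subgroup $G\subset SL(3,\C)$ there is a homeomorphism
\[
(z_1,\dots,z_g,p):\Theta^\circ\longrightarrow(\C^*)^g\times\h_{\rm reg}
\qquad\text{with}\qquad \pi|z_j|^2=\tfrac12L(\theta)^2\cdot E_j .
\]
On every chamber it is real analytic and Poisson, for the standard bracket on $\C^g$ and the zero bracket on $\h$. Thus the volumes of the compact exceptional divisors form the moment map of a free action of $(\R/\Z)^g$ on $\Theta^\circ$.
\end{thm}

The orbits of this action are the connected components of the fibres of $L$. We obtain the following refinement of Yamagishi's theorem, which our proof does not use.

\begin{cor}\label{cor:tori}
Let $Y$ be a projective crepant resolution of $\C^3/G$, and let $\sigma$ be its ample cone or the interior of a flopping wall of its nef cone.
\begin{itemize}
\item[(i)] $L^{-1}(\sigma)$ is a disjoint union of $|W|$ copies of $\sigma\times(\R/\Z)^g$.
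\item[(ii)] If $H\in\sigma$ is the class of a line bundle, the number of integral $\theta$ with $L(\theta)=H$ is
\[
|W|\cdot\det\bigl(-H\cdot E_i\cdot E_j\bigr)_{1\le i,j\le g}.
\]
\end{itemize}
\end{cor}

The next statement was known for abelian groups \cite[Proposition 3.8]{CI}. The non-abelian case is raised in \cite[Remark 3.9]{Ni}.

\begin{cor}\label{cor:II}
For every $G$ there are no walls of Type II in $\Theta$. In other words, no wall contracts a divisor to a point.
\end{cor}

We prove these results for graded non-commutative crepant resolutions (NCCRs) with a free summand, see Theorem \ref{general}. This covers dimer algebras and the iterated mutations of the McKay quiver at non-trivial vertices. Proposition \ref{mutation} shows that such a mutation changes neither the volumes nor the angles. We do not decide whether every flop is a mutation when $g>0$.

The main tool is a characterisation of the dual tautological bundle, among all extensions across the central fibre, by slope inequalities. The idea of choosing an extension in this way comes from Langton \cite{La} and from the optimal extensions of Chen and Sun \cite{CS}.

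Section \ref{sec:moduli} collects the known results that we use. Section \ref{sec:vol} shows that the volumes are coordinates on the movable cone. Section \ref{sec:opt} introduces optimal extensions, and Section \ref{sec:theta} proves the results above. The existence of optimal extensions is postponed to Section \ref{sec:exist}.

\subsection{Conventions}
We work over $\C$, crepant resolutions are projective, and modules are left modules. A coherent sheaf is \emph{compact} if its support is proper. Given a torsion pair $(\mathcal T,\mathcal F)$ in the heart of a bounded t-structure, we call $\langle\mathcal F[1],\mathcal T\rangle$ and $\langle\mathcal F,\mathcal T[-1]\rangle$ its tilts. Any bounded heart concentrated in degrees $-1,0$ (respectively $0,1$) is a tilt of the first (respectively second) kind \cite[Lemma 1.1.2]{Po}.

\section{Moduli spaces and crepant resolutions}\label{sec:moduli}

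Let $R=\bigoplus_{d\ge0}R_d$ be a finitely generated normal Gorenstein domain of dimension three with $R_0=\C$, and let $0\in X:=\Spec R$ be the vertex. We fix an NCCR
\[
\Lambda=\End_R\Bigl(\bigoplus_{i\in Q_0}M_i\Bigr),\qquad M_0=R,
\]
where the $M_i$ are indecomposable graded reflexive modules, pairwise non-isomorphic up to shift. So $\Lambda$ is Cohen--Macaulay over $R$ and has finite global dimension. The simple modules supported at $0$ are one-dimensional modules $S_i$, and each has a finite resolution by sums of the projectives $\Lambda e_j$. When $X=\C^3/G$ and the $M_i$ are the modules of covariants, $\Lambda$ is Morita equivalent to the skew group algebra.

Put $\delta:=(\operatorname{rk}M_i)$ and $\Theta:=\{\theta\in\R^{Q_0}\mid\theta(\delta)=0\}$. A module of dimension vector $\delta$ is \emph{$\theta$-stable} if $\theta$ is positive on its proper non-zero submodules \cite{Ki}. By a \emph{chamber} we mean a component of the complement of the hyperplanes $\theta(d)=0$, where $d$ is integral and $0<d<\delta$. These chambers subdivide the GIT chambers.

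\begin{thm}[{\cite{BKR}, \cite[Theorem 6.3.1 and Remark 6.6.1]{VdB}}]\label{bkr}
For every chamber $C$, the fine moduli space $\M_C$ of stable modules of dimension vector $\delta$ is a crepant resolution of $X$. Let $\mathcal R=\bigoplus\mathcal R_i$ be its tautological bundle, normalised by $\mathcal R_0=\OO$, and let $T_C:=\mathcal R^\vee$. Then
\[
\Phi_C:=\RHom(T_C,-):D^b(\M_C)\longrightarrow D^b(\Lambda)
\]
is an $R$-linear equivalence, with inverse $T_C\Lt-$.
\end{thm}

We also use the following facts from birational geometry (\cite{BCHM,Ko}; see \cite[\S3.2]{Ya}). There are finitely many crepant resolutions $f:Y\to X$, and they are connected by flops. They share the space $N^1$ of real numerical divisor classes and the compact prime divisors $E_1,\dots,E_g$. Their nef cones are rational polyhedral, and their union is the convex movable cone $\Mov$. A class $H$ which is nef on $Y$ is the pullback of an ample class under a birational contraction $Y\to\overline Y$, where $\overline Y$ depends only on $H$. This contraction is small (possibly an isomorphism) exactly when $H$ lies in the interior $\Mov^\circ$.

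The grading gives a $\C^*$-action on $\M_C$, and hence on all its flops. Write $F:=f^{-1}(0)$ and $\iota:Y^\circ:=Y\setminus F\hookrightarrow Y$. The $E_j$ and the exceptional curves of a small contraction are invariant, so they lie in $F$. In particular $Y^\circ$ does not depend on $Y$. By taking limits under the action, every compact curve is numerically equivalent to a cycle in $F$.

For $\theta\in\overline C$ define $L(\theta):=\sum\theta_ic_1(\mathcal R_i)$. If $\theta$ is integral, a multiple of this class is pulled back from the polarisation of the moduli space of $\theta$-semistable modules. So $L(\theta)$ is nef on $\M_C$, is ample if $\theta\in C$, and does not depend on the choice of $C$. We obtain a continuous map $L:\Theta\to\Mov$, and we put $\Theta^\circ:=L^{-1}(\Mov^\circ)$.

\begin{df}
Two chambers $C$ and $C'$ belong to the same \emph{sector} if $T_C|_{Y^\circ}$ and $T_{C'}|_{Y^\circ}$ are isomorphic as vector bundles with a right action of $\Lambda$.
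\end{df}

\section{Volumes of the compact exceptional divisors}\label{sec:vol}

Let $A$ be a compact sheaf on a crepant resolution $Y$, and let $m_j(A)$ be its length at the generic point of $E_j$. Since $K_Y$ is trivial, for a divisor $H$ we have
\begin{equation}\label{hilb}
\chi(A(nH))=\tfrac{n^2}{2}\sum_jm_j(A)\,H^2\cdot E_j+n\,H\cdot\ch_2(A)+\chi(A).
\end{equation}
For $(H,\beta)\in N^1\times\R^g$ we define
\[
Z_{H,\beta}(A):=H\cdot\ch_2(A)+\sum_j\beta_jm_j(A),
\]
\[
v_j(H):=\tfrac12H^2\cdot E_j,\qquad \tau_{ij}(H):=H\cdot E_i\cdot E_j .
\]
The function $Z_{H,\beta}$ is additive and vanishes on points. On one-dimensional sheaves it is the $H$-degree of the support cycle. Identifying $D\in\Z^g$ with $\sum D_jE_j$, we have
\begin{equation}\label{twist}
Z_{H,\beta}(A(D))=Z_{H,\beta+\tau(H)D}(A).
\end{equation}
For $H\in\Mov^\circ$ we always compute $v$ and $\tau$ on a resolution where $H$ is nef.

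\begin{lem}\label{indep}
Let $H\in\Mov^\circ$ be nef on $Y$ and $Y'$, and let $U\subset\overline Y$ be the open set over which both contractions are isomorphisms.
\begin{itemize}
\item[(i)] If compact sheaves $A$ on $Y$ and $A'$ on $Y'$ are isomorphic over $U$, then $Z_{H,\beta}(A)=Z_{H,\beta}(A')$. Moreover, $v(H)$ and $\tau(H)$ are the same on $Y$ and $Y'$.
\item[(ii)] The matrix $\tau(H)$ is negative definite.
\end{itemize}
\end{lem}

\begin{proof}
The class $H$ lies in the convex cone spanned by pullbacks of ample divisors on $\overline Y$. The identities in (i) are polynomial in $H$, and (ii) is a convex condition. So we may assume that $H$ is the pullback of a very ample divisor.

(i) The direct images of $A$ and $A'$ on $\overline Y$ agree outside a finite set, and the higher direct images have finite length. Hence the polynomials \eqref{hilb} differ by a constant. This proves the first claim. For the second, take $A=\OO_{E_i}$ and $A=\OO_{E_i}(E_j)$.

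(ii) A general $\Sigma\in|H|$ is a smooth surface, proper and generically finite over its image in $X$. The curves $E_j\cap\Sigma$ are non-zero, have no common components, and are contracted in $X$. Their intersection matrix $\tau(H)$ is therefore negative definite.
\end{proof}

Let $m:N^1\to\m:=N^1/\langle E_1,\dots,E_g\rangle$ be the projection. The degree on a compact curve in $Y^\circ$ factors through $\m$. Let $\m_+\subset\m$ be the open convex cone on which all these degrees are positive. The next result is analogous to the theorem of Kenyon and Okounkov \cite{KO} on the areas of the holes in the amoeba of a Harnack curve.

\begin{prop}\label{minkowski}
The map $(v,m):\Mov^\circ\to\R_{>0}^g\times\m_+$ is a homeomorphism.
\end{prop}

\begin{proof}
Let $H$ be nef on $Y$. It contracts $E_j$ exactly when $v_j(H)=0$. If it contracts a non-compact divisor then it contracts a curve in $Y^\circ$, which a small contraction never does. So $H\in\Mov^\circ$ if and only if $(v,m)(H)\in\R_{>0}^g\times\m_+$.

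Suppose that $H$ and $H+D$ lie in $\Mov^\circ$, with $0\ne D\in\R^g$. By Lemma \ref{indep},
\[
\sum_jD_j\bigl(v_j(H+D)-v_j(H)\bigr)=\int_0^1D^t\,\tau(H+sD)\,D\;ds<0 .
\]
Thus the map is injective. It is continuous, so it is open by invariance of domain.

Since the target is connected, it remains to show that the image is closed. Suppose that $(v,m)(H_n)$ converges in the target. We may assume that all $H_n$ are nef on one $Y$. If they are bounded, any limit point lies in $\Mov^\circ$ by the first paragraph. Otherwise a limit point $H\ne0$ of $H_n/\|H_n\|$ has $m(H)=0$ and $v(H)=0$. Then $H$ is a combination of the $E_j$, all of which it contracts, and it is numerically trivial over $\overline Y$. The negativity lemma gives $H=0$, a contradiction.
\end{proof}

\section{Tautological bundles as optimal extensions}\label{sec:opt}

\begin{lem}\label{chart}
For every chamber $C$ there is a linear isomorphism $\lambda_C:\Theta\to N^1\times\R^g$ such that $\theta\circ\Phi_C=Z_{\lambda_C(\theta)}$ on compact sheaves. Its first component equals $L$ on $\overline C$.
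\end{lem}

\begin{proof}
We have $\theta(\Phi_CA)=\sum\theta_i\chi(\mathcal R_i\otimes A)$. As $\theta(\delta)=0$, on sheaves of dimension at most one this is the degree with respect to $H:=\sum\theta_ic_1(\mathcal R_i)$. So it equals $Z_{H,\beta}$, where $\beta$ is fixed by the values on the $\OO_{E_j}$.

The functor $\Phi_C$ identifies the Grothendieck group of sheaves supported on $F$ with $\Z^{Q_0}$, and the class of a point with $\delta$. Hence every $Z_{H,\beta}$ restricts on this group to a unique $\theta\in\Theta$. The restriction determines $(H,\beta)$, because curves in $F$ span the dual of $N^1$.
\end{proof}

Fix a sector, and let $T^\circ$ be the corresponding bundle on $Y^\circ$. An \emph{extension} of $T^\circ$ to $Y$ is a coherent subsheaf $T\subset\iota_*T^\circ$ which restricts to $T^\circ$.

\begin{df}
Let $H$ be nef on $Y$ and let $Z=Z_{H,\beta}$. An extension $T$ is \emph{optimal} for $(H,\beta)$ if
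\begin{itemize}
\item[(a)] $Z(A)\ge0$ for every quotient $A$ of $T$ supported on $F$, and
\item[(b)] $Z(A)\le0$ for every coherent subsheaf $A$ of $\iota_*T^\circ/T$.
\end{itemize}
\end{df}

For a chamber $C$ in the sector and $D\in\Z^g$, let $\lambda_{C,D}$ be $\lambda_C$ followed by $(H,\beta)\mapsto(H,\beta+\tau(H)D)$, with $\tau$ computed on $\M_C$. Put $K_{C,D}:=\lambda_{C,D}(\overline C)$. By \eqref{twist},
\begin{equation}\label{theta}
\theta_i=Z_{\lambda_{C,D}(\theta)}\bigl(T_C(-D)\Lt S_i\bigr).
\end{equation}

\begin{prop}\label{optimal}
The extension $T_C(-D)$ is optimal for every $(H,\beta)\in K_{C,D}$.
\end{prop}

\begin{proof}
By \eqref{twist} and continuity we may take $D=0$ and $(H,\beta)=\lambda_C(\theta)$ with $\theta\in C$. Write $T=T_C$, $\Phi=\Phi_C$ and $P_y=\Phi\OO_y$. Finite-dimensional modules carry the torsion pair
\[
\mathfrak T=\{N\mid\theta<0\text{ on all non-zero quotients of }N\},
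\]
\[
\mathfrak F=\{N\mid\theta\ge0\text{ on all submodules of }N\}.
\]
On the heart $\mathcal A:=\Phi^{-1}\langle\mathfrak F,\mathfrak T[-1]\rangle$ we have $Z\ge0$. Following \cite[Lemma 10.1]{Br}, we show that $\mathcal A$ is a tilt of the category of compact sheaves.

Since $P_y$ is stable, a non-zero map $P_y\to N$ with $N\in\mathfrak F$ is injective, and its cokernel lies in $\mathfrak F$. Also $\Hom(N,P_y)=0$ for $N\in\mathfrak T$. So $\mathcal A$ is generated under extensions by
\begin{itemize}
\item the sheaves $\OO_y$;
\item the objects $\Phi^{-1}N$ with $N\in\mathfrak F$ and $\Hom(P_y,N)=0$ for all $y$;
\item the objects $\Phi^{-1}N[-1]$ with $N\in\mathfrak T$.
\end{itemize}
Let $A$ be of one of the last two kinds. By Serre duality, $\Hom(A,\OO_y[i])=0$ for all $y$ unless $0\le i\le2$. Thus $A$ is locally a complex of vector bundles in degrees $-2,-1,0$. Its cohomology in degree $-2$ is torsion-free and compact, hence zero. It follows that $\mathcal A=\langle\mathcal F[1],\mathcal T\rangle$ for a torsion pair of compact sheaves, with $Z\ge0$ on $\mathcal T$ and $Z\le0$ on $\mathcal F$.

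As $\Phi\mathcal A$ lies in degrees $0$ and $1$, we have $\Hom(T,\mathcal F)=0$ and $\Ext^2(T,\mathcal T)=0$. The first vanishing puts every compact quotient of $T$ in $\mathcal T$, which proves (a). For $A\in\mathcal T$ the second gives
\[
\Hom(A,\iota_*T^\circ/T)\subset\Ext^1(A,T)=\Ext^2(T,A)^*=0 .
\]
So every coherent subsheaf of $\iota_*T^\circ/T$ lies in $\mathcal F$, which proves (b).
\end{proof}

Since $\OO$ is a summand of $T_C$, we can apply (a) to $\OO_{E_j}$ and (b) to $\OO_{E_j}(E_j)$. The values of $Z$ on these sheaves are $\beta_j-\frac12\tau_{jj}$ and $\beta_j+\frac12\tau_{jj}$. Therefore
\begin{equation}\label{bound}
|\beta_j|\le-\tfrac12\,H\cdot E_j^2\qquad\text{on }K_{C,0}.
\end{equation}

\begin{prop}\label{glue}
Let $C$ and $C'$ belong to the same sector, and let $(H,\beta)\in K_{C,D}\cap K_{C',D'}$ with $H\in\Mov^\circ$. Then $\lambda_{C,D}^{-1}(H,\beta)=\lambda_{C',D'}^{-1}(H,\beta)$.
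\end{prop}

\begin{proof}
The class $H$ is nef on $\M_C$ and $\M_{C'}$. Take $U$ as in Lemma \ref{indep}, so that $Z=Z_{H,\beta}$ is a well-defined additive function of coherent sheaves on $U$ supported on $F\cap U$. Let $T$ and $T'$ be the restrictions of $T_C(-D)$ and $T_{C'}(-D')$ to $U$. Both still satisfy (a) and (b), because coherent subsheaves extend from open sets.

Consider the sheaf of right $\Lambda$-modules
\[
A:=T/(T\cap T')\cong(T+T')/T' .
\]
Condition (a) for $T$ and condition (b) for $T'$ give $Z(Ae_j)=0$ for every vertex $j$. Resolving $S_i$ by the modules $\Lambda e_j$, we get $Z(A\Lt S_i)=0$. Hence $Z(T\Lt S_i)=Z((T\cap T')\Lt S_i)$. By symmetry this also equals $Z(T'\Lt S_i)$, and we conclude by \eqref{theta}.
\end{proof}

The last ingredient is proved in Section \ref{sec:exist}.

\begin{prop}\label{exist}
Let $H$ be a rational ample class on a crepant resolution $Y$, and suppose that $1,\beta_1,\dots,\beta_g$ are linearly independent over $\Q$. Then every sector contains a chamber $C$ such that $(H,\beta)\in K_{C,D}$ for some $D$.
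\end{prop}

\section{The global structure of $\Theta$}\label{sec:theta}

\subsection{Actions and angles}

For a sector $w$, let $\Theta^\circ_w$ be the intersection of $\Theta^\circ$ with the union of the closures of its chambers. For $\theta\in\overline C\cap\Theta^\circ$ with $\lambda_C(\theta)=(H,\beta)$, we define the \emph{angles} of $\theta$ by
\[
b(\theta):=\tau(H)^{-1}\beta\ \in(\R/\Z)^g .
\]
We regard $v$ and $m$ as functions on $\Theta^\circ$ through $L$.

\begin{thm}\label{general}
Let $\Lambda$ be as in Section \ref{sec:moduli}.
\begin{itemize}
\item[(i)] The angles do not depend on the choice of $C$. The sets $\Theta_w^\circ$ are the connected components of $\Theta^\circ$, and the maps
\[
\Theta_w^\circ\xrightarrow{\ (L,b)\ }\Mov^\circ\times(\R/\Z)^g\xrightarrow{\ (v,m)\times1\ }\R_{>0}^g\times\m_+\times(\R/\Z)^g
\]
are homeomorphisms.
\item[(ii)] On every chamber, the components of $m$ are Casimir functions of the bracket \eqref{bracket}, and
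\[
\{v_i,v_j\}=0,\qquad\{b_i,b_j\}=0,\qquad\{v_i,b_j\}=\delta_{ij}.
\]
\end{itemize}
\end{thm}

\begin{proof}
Fix $w$ and put $\mathcal P:=\Mov^\circ\times\R^g$. By Lemma \ref{indep}, the formula $D\cdot(H,\beta)=(H,\beta+\tau(H)D)$ defines a free and proper action of $\Z^g$ on $\mathcal P$. The map $(H,\beta)\mapsto(H,\tau(H)^{-1}\beta)$ identifies the quotient with $\Mov^\circ\times(\R/\Z)^g$.

\emph{Step 1. The inverse map.} By \eqref{bound}, the cones $K_{C,D}$ with $C$ in $w$ form a locally finite family on $\mathcal P$. Their union is closed in $\mathcal P$, and it is dense by Proposition \ref{exist}, so they cover $\mathcal P$. By Proposition \ref{glue}, the maps $\lambda_{C,D}^{-1}$ glue to a continuous $\Z^g$-invariant map
\[
\xi:\mathcal P\longrightarrow\Theta
\]
with image $\Theta^\circ_w$. A point $\theta$ of a chamber $C$ lies in the closure of no other chamber. So if $C$ is in $w$, the preimage of $\theta$ is the single orbit $\{\lambda_{C,D}(\theta)\}_D$.

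\emph{Step 2. The map $\xi$ is open.} Let $x\in\mathcal P$. Finitely many cones contain $x$, and $\xi$ is linear and injective on each. So near $x$ the map $\xi$ is the cone over a piecewise linear map from the sphere of directions at $x$ to the sphere of directions at $\xi(x)$. By Step 1, a general direction has at most one preimage, and the directions in some open set have exactly one. The map of spheres therefore has odd degree and is surjective. Hence $\xi$ is open at $x$.

\emph{Step 3. Injectivity.} Suppose that two distinct points of $\mathcal P/\Z^g$ have the same image. Disjoint neighbourhoods of them have open images, whose intersection is non-empty and so meets a chamber. This contradicts Step 1. Thus $\xi$ induces a homeomorphism of $\mathcal P/\Z^g$ onto the open set $\Theta_w^\circ$, with inverse $(L,b)$. The sets $\Theta^\circ_w$ for different sectors are disjoint, since they are open and no chamber meets two of them. With Proposition \ref{minkowski}, this proves (i).

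\emph{Step 4. The bracket.} By Serre duality, the right side of \eqref{bracket} is the Euler form $\chi(S_i,S_j)$. In the chart $\lambda_C$, Riemann--Roch gives
\[
\{Z(A),Z(A')\}=\chi(A,A')=\ch_2(A)\cdot\ch_1(A')-\ch_1(A)\cdot\ch_2(A')
\]
for classes supported on $F$. In particular $\delta$ lies in the kernel, so the bracket is defined on $\Theta$. The function $\beta_j$ is the value of $Z$ on a rational class with $\ch_1=E_j$ and $\ch_2$ numerically zero. For curves $\ell$ and $\ell'$ we obtain
\[
\{H\cdot\ell,H\cdot\ell'\}=0,\qquad\{\beta_i,\beta_j\}=0,\qquad\{H\cdot\ell,\beta_j\}=E_j\cdot\ell .
\]
So the components of $m$ are Casimir functions. Each level set of $m$ in $N^1\times\R^g$ is the cotangent bundle of the corresponding level set in $N^1$, and $\beta_j$ is the momentum of the constant vector field $\partial_{E_j}$. Since $\partial_{E_j}v_i=\tau_{ij}$, the function $b_i$ is the momentum of $\partial/\partial v_i$. Hence $(v,b)$ are canonical coordinates, which is (ii).
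\end{proof}

\subsection{Proofs of Theorem \ref{main} and its corollaries}\label{sec:proof}

Let $X=\C^3/G$. We first describe $\h$. View $\theta$ as a class function vanishing at $1$, so that $\theta\circ\Ind_{G_x}^G$ is its restriction to $G_x$. A non-trivial element of $G_x$ fixes only one line pointwise. So the sets $G_x\setminus\{1\}$ for the chosen lines meet disjoint collections of conjugacy classes, and conjugate elements of $G_x$ are conjugate under the stabiliser of $\C x$. This stabiliser acts on the Dynkin diagram of $G_x$, and $\h$ is the sum of the fixed subspaces in the Cartan subalgebras. We take $W$ to be the product of the fixed subgroups of the Weyl groups. As for any folding, it acts simply transitively on the components of $\h_{\rm reg}$.

\begin{proof}[Proof of Theorem \ref{main}]
A $G$-constellation supported on the orbit of $x\ne0$ is induced from a $G_x$-constellation supported at $x$. It is $\theta$-stable exactly when the latter is stable for $\theta\circ\Ind_{G_x}^G$. In the two-dimensional theory \cite{Kr,CaS}, stability depends only on the Weyl chamber, and the degrees of the polarisation on the exceptional curves are the values of the parameter on the simple roots of that chamber.

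The first fact shows that chambers over the same component of $\h_{\rm reg}$ belong to the same sector. The sector determines the linear forms $\theta\mapsto L(\theta)\cdot\ell$ for compact curves $\ell\subset Y^\circ$. So by the second fact it determines the component. Since $X$ is $\Q$-factorial, $\m$ is spanned by the non-compact exceptional divisors, and these curves span its dual. The second fact therefore gives, for each sector, a linear isomorphism $\m\cong\h$ which takes $m$ to $p$ and $\m_+$ to the corresponding component.

Now put $z_j:=\sqrt{v_j/\pi}\;e^{2\pi\sqrt{-1}\,b_j}$ and apply Theorem \ref{general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tori}]
There are $|W|$ sectors, so (i) follows from Theorem \ref{general}. For (ii), the parameter $\xi(H,\beta)$ is integral exactly when $Z_{H,\beta}$ is integral on sheaves supported on $F$. Since $H$ has integral degree on curves, this means that $\beta_j-\frac12\tau_{jj}(H)\in\Z$ for all $j$. Such $\beta$ form $|\det\tau(H)|$ orbits under $\tau(H)\Z^g$.
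\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:II}]
Let $\theta\in\overline C$ and $\lambda_C(\theta)=(H,\beta)$. If $H$ contracts $E_j$ to a point, then $H\cdot\ell=0$ for every curve $\ell\subset E_j$. Hence $H\cdot E_j^2=0$, and $\beta_j=0$ by \eqref{bound}. So such $\theta$ lie in a subspace of codimension at least two.
\end{proof}

\begin{ex}
Let $G=\frac13(1,1,1)$, so that $g=1$, $E=\mathbb P^2$ and $\h=0$. The degree of $L(\theta)$ on a line in $E$ is
\[
k=\max(\theta_1+2\theta_2,\ \theta_2+2\theta_0,\ \theta_0+2\theta_1).
\]
We have $v=k^2/2$, $\tau=-3k$ and $\{\theta_1,\theta_2\}=-3$. On the GIT chamber $\theta_2>0$, $\theta_1+\theta_2>0$ of the $G$-Hilbert scheme, the angle is $b=-(\theta_1+4\theta_2)/6k$, and it ranges over an interval of length $1/3$. The orbits are the triangles on which $k$ is constant. For integral $k$ they contain $3k$ lattice points, as Corollary \ref{cor:tori} predicts.
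\end{ex}

\begin{ex}
For the tetrahedral group, $g=0$ and $\h$ has type $A_1\times A_2$. In the notation of \cite{NS}, one component of $\Theta^\circ$ is given by $\theta_3>0$, $\theta_1+\theta_3>0$ and $\theta_2+\theta_3>0$. It is subdivided by the five GIT chambers found there, and $\Theta^\circ$ consists of twelve copies of it.

For the simple group of order $168$, $g=1$. The stabilisers $G_x$ have orders $3$ and $4$, and both diagrams are folded, so $\h$ has type $A_1\times B_2$. Each polarised crepant resolution corresponds to sixteen circles in $\Theta\cong\R^5$.
\end{ex}

\subsection{Invariance under mutation}

Let $k\ne0$ be a vertex with $\Ext^1(S_k,S_k)=0$. Let $\Lambda'$ be a second algebra as in Section \ref{sec:moduli}, and let $\Xi:D^b(\Lambda)\to D^b(\Lambda')$ be an $R$-linear equivalence given by a graded tilting complex, with $\Xi(\Lambda e_0)=\Lambda'e_0$. We call $\Xi$ a \emph{positive} (respectively \emph{negative}) \emph{mutation} if the finite-dimensional $\Lambda'$-modules correspond to the tilt at $S_k$ which contains $S_k[1]$ (respectively $S_k[-1]$). The mutation functors of \cite{IW,NS} are of this kind. The next proof follows the reflection functor argument of \cite{NS}.

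\begin{prop}\label{mutation}
Let $\theta\in\Theta^\circ$. If $\Xi$ is positive and $\theta_k>0$, or if $\Xi$ is negative and $\theta_k<0$, then $\theta$ and $\theta':=\theta\circ\Xi^{-1}$ have the same class $L$ and the same angles.
\end{prop}

\begin{proof}
By continuity we may assume that $\theta$ lies in a chamber $C$. We treat the positive case, as the other is dual. A $\theta$-stable module $P$ has $\Hom(P,S_k)=0$, so it lies in the tilted heart. A proper non-zero subobject $N$ of $P$ in that heart is a module with an exact sequence $0\to S_k^{\oplus r}\to N\to P$. If $I$ is the image in $P$, then $\theta(N)=r\theta_k+\theta(I)>0$. Thus $\Xi P$ is $\theta'$-stable.

So $\Xi$ turns the tautological family on $\M_C$ into a family of stable $\Lambda'$-modules, with summand $\OO$ at the vertex $0$. The classifying map is a birational morphism between crepant resolutions, hence an isomorphism. The tautological equivalence for $\Lambda'$ is therefore $\Xi\Phi_C$, and $\theta$ and $\theta'$ define the same function $Z_{H,\beta}$.
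\end{proof}

\section{Existence of optimal extensions}\label{sec:exist}

We now prove Proposition \ref{exist}. Fix a sector with bundle $T^\circ$, and write $Z=Z_{H,\beta}$. Then $Z$ is positive on one-dimensional sheaves, and it is non-zero on two-dimensional sheaves by the choice of $\beta$. On the subsheaves of a fixed compact sheaf, $Z$ is bounded above, by the Harder--Narasimhan filtration. Its values there lie in finitely many cosets of a discrete subgroup of $\R$, so it attains a maximum.

\emph{Step 1. Bounds.} The matrix $\tau(H)$ is negative definite with non-negative entries off the diagonal. So there is $D_0\in\Z_{>0}^g$ such that all entries of $\tau(H)D_0$ are negative. Choose a reflexive extension $T_1$ of $T^\circ$ to $Y$. Then $\iota_*T^\circ=\bigcup_nT_1(nD_0)$.

The sheaf $T_1(D_0)/T_1$ is pure of dimension two or zero, so it has a finite filtration whose factors $A$ are torsion-free sheaves on the $E_j$. By \eqref{twist}, for all large $n$ the function $Z$ is non-positive on subsheaves of $A(nD_0)$ and non-negative on quotients of $A(-nD_0)$. Both properties pass to extensions of sheaves. Hence, for large $n$, the sheaf $T_+:=T_1(nD_0)$ satisfies (b) and $T_-:=T_1(-nD_0)$ satisfies (a). For (a), note that in any quotient of $T_-$ supported on $F$, the image of $T_-(-n'D_0)$ has dimension at most one when $n'$ is large.

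\emph{Step 2. The extension.} Among the sheaves $T_-\subset T\subset T_+$ which maximise $Z(T/T_-)$, choose one that is maximal under inclusion. For extensions $T'\subset T\subset T''$ we have
\begin{align*}
Z(T/T')&=Z\bigl(T/(T'+T_-)\bigr)+Z\bigl(T_-/(T'\cap T_-)\bigr)\ge0,\\
Z(T''/T)&=Z\bigl((T''\cap T_+)/T\bigr)+Z\bigl((T''+T_+)/T_+\bigr)\le0 .
\end{align*}
So $T$ is optimal. If $Z(T''/T)=0$, then $T''/T$ has finite length. In that case $T''\subset T_+$ because $T_+$ is reflexive, and $T''=T$ by maximality. Thus the inequality in (b) is strict for non-zero sheaves. Together with (a), this gives
\begin{equation}\label{vanish}
\Hom(T,\iota_*T^\circ/T)=0 .
\end{equation}

\emph{Step 3. The equivalence.} The local cohomology sheaves of $T$ along $F$ are $0$ in degree zero and $\iota_*T^\circ/T$ in degree one. By \eqref{vanish}, the groups $\Ext^i_F(T,T)$ with supports in $F$ vanish for $i\le1$. By Theorem \ref{bkr} we have $\Ext^i(T^\circ,T^\circ)=H^i(X\setminus0,\Lambda^{\rm op})$. As $\Lambda$ has depth three, this is $\Lambda^{\rm op}$ for $i=0$ and zero for $i=1$. Therefore $\End(T)=\Lambda^{\rm op}$ and $\Ext^1(T,T)=0$.

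For $i\ge2$ the module $\Ext^i(T,T)$ is supported at $0$. By Grothendieck duality for $f$ and local duality on $X$, it is dual to $\Ext_F^{3-i}(T,T)=0$. So $\Psi:=T\Lt-$ is fully faithful, with right adjoint $\Phi:=\RHom(T,-)$.

We claim that these functors are inverse equivalences between compactly supported complexes on $Y$ and complexes with finite-dimensional cohomology over $\Lambda$. The argument is the one used in \cite{BKR}. Let $A$ have compact support, and consider the triangle $\Psi\Phi A\to A\to A'$. Then $\Phi A'=0$. By Serre duality $A'$ is orthogonal to the image of $\Psi$ on both sides, so the triangle splits. Each $\OO_y$ is indecomposable and has $\Phi\OO_y\ne0$, so it lies in the image of $\Psi$. Thus $A'$ is orthogonal to all $\OO_y$, and $A'=0$.

\emph{Step 4. Local freeness.} Let $\mathcal T$ be the torsion class of compact sheaves all of whose quotients have $Z\ge0$, and let $\mathcal F$ be the corresponding torsion-free class. A subsheaf maximising $Z$ always lies in $\mathcal T$, so $Z<0$ on the non-zero objects of $\mathcal F$. These objects are pure of dimension two, hence supported on $F$. On $\mathcal A:=\langle\mathcal F[1],\mathcal T\rangle$ we therefore have $Z\ge0$, with equality only for sheaves of finite length. In particular each $\OO_y$ is simple in $\mathcal A$.

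We check that $\Phi\mathcal A$ lies in degrees $0$ and $1$.
\begin{itemize}
\item For every compact sheaf $A$, we have $\Ext^3(T,A)=\Hom(A,T)^*=0$.
\item For $A\in\mathcal F$, we have $\Hom(T,A)=0$ by (a).
\item For $A\in\mathcal T$ supported on $F$, the strict form of (b) gives
\[
\Ext^2(T,A)^*=\Ext^1(A,T)=\Hom(A,\iota_*T^\circ/T)=0 .
\]
\item A compact sheaf $A$ supported on $Y^\circ$ has dimension at most one, so $\Ext^2(T,A)=0$.
\end{itemize}
Hence $\Phi\mathcal A=\langle\mathfrak F,\mathfrak T[-1]\rangle$ for a torsion pair $(\mathfrak T,\mathfrak F)$ of finite-dimensional modules. The object $P_y:=\Phi\OO_y$ is simple in this heart and has non-zero cohomology in degree zero, so it lies in $\mathfrak F$. Thus $\Ext^1(T,\OO_y)=0$ for all $y$, and $T$ is locally free.

\emph{Step 5. Stability.} Put $\theta_i:=Z(\Psi S_i)$. Then $\theta\circ\Phi=Z$ on sheaves supported on $F$, and in particular $\theta(\delta)=0$. On a one-dimensional sheaf both sides depend only on the numerical class of its support cycle. So the equality holds for all compact sheaves.

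Let $N$ be a proper non-zero submodule of $P_y$. Then $N\in\mathfrak F\subset\Phi\mathcal A$, so $\theta(N)\ge0$. If $\theta(N)=0$, then $\Psi N$ is a sheaf of finite length, and the dimension vector of $N$ is a multiple of $\delta$. This is impossible. So $T^\vee$ is a family of $\theta$-stable modules on $Y$.

Choose a chamber $C$ with $\theta\in\overline C$. The family remains stable for parameters in $C$, so it defines a birational morphism $Y\to\M_C$ over $X$. Both are crepant resolutions, so this is an isomorphism. The line bundle $Te_0$ is trivial on $Y^\circ$, hence equals $\OO(-D)$ for some $D\in\Z^g$, and $T\cong T_C(-D)$. Therefore $C$ belongs to the given sector, and $(H,\beta)=\lambda_{C,D}(\theta)\in K_{C,D}$. \qed

\end{document}
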